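\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jap}[1]{\langle #1\rangle}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}
\title[Boltzmann equation for reacting gases]{Derivation of the Boltzmann equation for polyatomic and reacting gases from Newtonian atoms with short range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82C40, 35Q20, 70F10}
\keywords{Boltzmann--Grad limit; polyatomic and reacting gases; traveling Maxwellians; stability in $L^1$}

\begin{abstract}
This paper derives the Boltzmann equation of a polyatomic, chemically reacting gas from Newton's equations for its atoms, in the Boltzmann--Grad limit and in any dimension $d\geq2$. The atoms interact through stable pair potentials of finite range, and the molecules are the bound states of these potentials. They may have any size, and collisions may excite, rearrange or dissociate them. Convergence holds in total variation, for short times when the data are large and for all times near vacuum. The proof moves the traveling Maxwellian barrier of the Kaniel--Shinbrot method from the one-particle density, where it is no longer available, to the centers of mass of collision clusters. We close with an $L^1$-stability estimate for the limiting equation.
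\end{abstract}

\maketitle

\section{Introduction}

This work concerns dilute gases whose particles are molecules, which rotate, vibrate, exchange atoms and break up. Our goal is to obtain their kinetic description from classical mechanics, without prescribing either the molecules or their reactions.

More precisely, consider atoms in $\R^d$, $d\geq2$, with masses $\kappa_i$, that obey
\begin{equation}\label{newton}
\kappa_i\,\ddot x_i=-\frac1\eps\sum_{j\neq i}\nabla\Phi_{ij}\Big(\frac{x_i-x_j}{\eps}\Big).
\end{equation}
The potentials have range one and may have attractive wells. Some groups of atoms then stay together forever if left alone, and these are the molecules. A molecule has a position $x$ and a state $m=(v,\xi)$, made of its velocity and its internal coordinates. We place a number of molecules of order
\[
\mu:=\eps^{1-d}
\]
at random and let $\eps\to0$. Their density is expected to solve
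\begin{equation}\label{boltz}
\partial_tf+v\cdot\nabla_xf=\Pi\,Q(f,f),\qquad f(0,x,m)=f_0(x,m).
\end{equation}
The operator $Q$ describes encounters of two molecules with any number of products, and $\Pi$ is the average over the internal motion. Both are defined below.

Equations of this type are the basis of the kinetic theory of polyatomic and reactive flows. They go back to Taxman \cite{taxman}, Ludwig and Heil \cite{ludwig-heil} and Hoffman and Dahler \cite{hoffman-dahler}; see \cite{giovangigli} for a general account. These derivations are formal. To our knowledge, no rigorous derivation from \eqref{newton} is available on any time interval, even for a diatomic gas.\\

The monatomic case is much better understood. Lanford \cite{lanford} treated hard spheres for short times, and his theorem was extended to short range potentials in \cite{king}, \cite{gst} and \cite{pss}. Illner and Pulvirenti \cite{illner-pulvirenti} obtained all times for a rare cloud of hard spheres in vacuum. Bodineau, Gallagher, Saint-Raymond and Simonella \cite{bgss} gave a new proof of Lanford's theorem by a cluster expansion on real trajectories, which we use here.

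More recently, Deng, Hani and Ma \cite{dhm} reached any finite time during which the solution of the Boltzmann equation stays regular. Long times for short range potentials are treated in \cite{djw} and \cite{openai}. The last reference is the closest to our setting, since it allows attractive wells and clusters formed by the dynamics. Its gas starts from separated atoms, however, and the limit is again the monatomic equation.\\

Three difficulties arise when molecules make up a positive fraction of the gas. First, the two-atom density of a diatomic gas is of order $\mu\eps^{-d}=\mu^2/\eps$, so the uniform bounds on correlation functions behind Lanford's argument fail at time zero. Second, the outcome of a collision depends on internal phases that oscillate on the time scale $\eps$, through a many-body scattering map that is only known to be measurable. Third, energy passes between internal and translational motion. The quantity $\sum|x-tv|^2$, summed over molecules, can then increase in a collision, and the argument of \cite{illner-pulvirenti} is lost.

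Our starting point is the treatment of the Cauchy problem by Alonso and Gamba \cite{alonso-gamba}, which builds on \cite{kaniel-shinbrot}, \cite{illner-shinbrot} and \cite{toscani}. There, a monotone iteration is trapped by traveling Maxwellians with time dependent parameters. The iteration closes for all times because the collision frequency of such a barrier is integrable in time. In a reacting gas the traveling Maxwellian is not a barrier for the molecules. We observe that it still bounds the \emph{center of mass} of any isolated cluster of molecules, whatever happens inside the cluster, and we run the barrier argument on clusters.

The main result is Theorem \ref{main}. For data below a Maxwellian, the density of molecules converges in total variation to the unique solution of \eqref{boltz}, and the empirical measure obeys the law of large numbers. This holds for a short time if the data are large and for all times if they are small. Nothing is assumed about the bound states, the ergodicity of the internal motion, the cross sections or the smoothness of $f_0$. We do not obtain a rate, nor the long times of \cite{dhm} for large data.\\

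The plan is the following. Section 2 constructs the collision operator from classical scattering theory. Section 3 builds the barrier for clusters and deduces an expansion of the density that converges uniformly in $\eps$. Section 4 computes the limit of each term. Section 5 proves the main theorem and the $L^1$-stability of solutions.

\subsection{Assumptions on the model}
The atoms belong to finitely many species. The masses $\kappa_i\geq1$ and the potentials $\Phi_{ij}(q)=\Phi_{ji}(-q)$ depend only on the species. We assume:
\begin{itemize}
\item[\it(A.1)] $\Phi_{ij}\in C^2(\R^d\setminus\{0\})$ vanishes for $|q|\geq1$. At the origin it either has a $C^2$ extension or tends to $+\infty$.
\item[\it(A.2)] Stability: there is $B\geq0$ such that $\sum_{i<j}\Phi_{ij}(q_i-q_j)\geq-B\sum_i\kappa_i$ for every finite configuration.
\end{itemize}
Smoothly truncated Lennard-Jones potentials are an example. By conservation of energy, \eqref{newton} defines a global flow for any finite number of atoms. Two atoms are \emph{in contact} if their distance is at most $\eps$.

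\subsection{Notation and spaces}
Take $\eps=1$ for the moment. A finite group of atoms has a mass $\kappa$, a center of mass velocity $v$ and an internal state $\xi=(q_i,p_i)_i$, which lists positions and velocities relative to the center of mass. States that differ by a relabeling are identified. The isolated motion of the group defines a flow $\phi_\tau$ on internal states that preserves the Lebesgue measure $d\xi$. We also write $\phi_\tau(v,\xi)=(v,\phi_\tau\xi)$. The \emph{size} of the group is
\[
h:=\text{kinetic energy}+\text{potential energy}+(B+1)\kappa=h_0(\xi)+\tfrac12\kappa|v|^2 .
\]
It is conserved, and it is additive over groups that are not in contact. By (A.2),
\begin{equation}\label{size}
\text{number of atoms}\leq\kappa\leq h,\qquad \sum_i|v_i|\leq h,
\end{equation}
where the $v_i$ are the velocities of the atoms.\\

\noindent\textbf{Definition.} A group is a \emph{molecule} if $|q_i(\tau)|\leq d\kappa^2$ for all $i$ and $\tau\in\R$, and if for every $\tau$ the graph of the contacts that occur during $[\tau,\infty)$ is connected.\\

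Single atoms are molecules, and Lemma \ref{hunziker} shows that almost every bound state is one. Let $\Sigma$ be the set of internal states of molecules of all compositions, and let $\Omega=\R^d\times\Sigma$ with the measure $dm=dv\,d\xi$. The sets $\{h\leq E\}\subset\Omega$ are invariant and have finite measure. Hence the mean ergodic theorem defines
\[
\Pi F=\lim_{L\to\infty}\frac1L\int_0^LF\circ\phi_{-\tau}\,d\tau\quad\text{in }L^1(\R^d\times\Omega).
\]
We call $F$ \emph{invariant} if $F\circ\phi_\tau=F$ a.e. for all $\tau$. Set $(S_tF)(x,m)=F(x-tv,m)$, $\jap t=(1+t^2)^{1/2}$ and $\Lambda(T)=\int_0^T\jap s^{-d}ds$, so that $\Lambda(\infty)<\infty$. For fixed $\alpha,\beta>0$, the traveling Maxwellian is
\[
M(t,x,v)=\exp\left(-\alpha|x-tv|^2-\beta|v|^2\right).
\]
A Gaussian integration gives, for any $\varrho>0$,
\begin{equation}\label{disp}
\sup_x\int_{\R^d}(1+|v|)\,M(t,x,v)^{\varrho}\,dv\leq C_\varrho\,\jap t^{-d}.
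\end{equation}

\subsection{Initial state and observables}
The datum is a measurable function such that
\begin{itemize}
\item[\it(A.3)] $f_0$ is invariant and $0\leq f_0(x,v,\xi)\leq g(\xi)\,M(0,x,v)^{\kappa}$, where
\[
A:=\int_\Sigma g\,h_0\,e^{\beta h_0}\,d\xi<\infty .
\]
\end{itemize}
At scale $\eps$, the molecule $z=(x,v,\xi)$ has its atoms at $x+\eps q_i$ with velocities $v+p_i$. A configuration $Z=(z_1,\dots,z_n)$ is \emph{admissible} if no two atoms of different molecules are in contact. The initial state of the gas is grand canonical: its law is proportional to
\[
\sum_{n\geq0}\frac{\mu^n}{n!}\,f_0^{\otimes n}(Z)\,\mathbf 1_{\{Z\text{ admissible}\}}\,dZ .
\]
The atoms then move according to \eqref{newton}.

To observe the gas at time $t$, link two atoms if they are in contact at some time of $[t,t_\eps]$, where $t_\eps:=t+\sqrt\eps$. Each connected component $G$ has, at time $t$, a center of mass $x_G$ and a state $m_G$, with internal positions measured in units of $\eps$. For a bounded Borel function $\psi$ we put
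\[
O_\psi=\sum_G\psi(x_G,m_G),\qquad \int\psi\,dF^\eps(t)=\mu^{-1}\,\mathbb E\,O_\psi .
\]
Thus $F^\eps(t)$ is a measure on positions and states of arbitrary groups. Functions on $\R^d\times\Omega$ are regarded as measures on this larger space, and $\|\cdot\|$ is the total variation norm.

\section{Molecules and the collision operator}

In this section $\eps=1$. The first lemma is essentially Hunziker's asymptotic completeness theorem \cite{hunziker}. We include a short proof, based on a one-dimensional version of Graf's convex function \cite{graf}, \cite{derezinski-gerard}.

\begin{Lemma}\label{hunziker}
\begin{itemize}
\item[\it(i)] In every motion of finitely many atoms, the atoms split into fragments with the following properties for large $\tau$: different fragments are not in contact, their centers of mass have constant and distinct velocities, and their diameters are bounded.
\item[\it(ii)] Almost every internal state with a bounded forward orbit belongs to $\Sigma$.
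\end{itemize}
\end{Lemma}
\begin{proof}
Let $q_i(\tau)$ be the positions. Fix a unit vector $e$ and $c\in\R$. Put $y_i=e\cdot q_i-c\tau$ and
\[
F(\tau)=\max_I\Big\{\sum_{i\in I}\kappa_iy_i(\tau)+\kappa(I)^2\Big\},
\]
where $I$ runs over all sets of atoms and $\kappa(I)$ is the mass of $I$. Let $I$ be a maximizer at $\tau_0$, with $i\in I$ and $j\notin I$. Comparison with $I\setminus\{i\}$ and $I\cup\{j\}$ gives
\[
y_i\geq\kappa_i-2\kappa(I),\qquad y_j\leq-\kappa_j-2\kappa(I),
\]
so that $y_i-y_j\geq2$. No force acts between $I$ and its complement near $\tau_0$, and the expression in braces is therefore affine there. The continuous function $F$ has a local supporting line at every point, so it is convex. Note also that $0\leq F-\sum_i\kappa_i(y_i)_+\leq\kappa^2$.

(i) Velocities are bounded, so $F(\tau)/\tau$ has a finite limit. Hence $\sum_i\kappa_i(e\cdot q_i/\tau-c)_+$ converges for every $c$. It follows that the measures $\sum_i\kappa_i\delta_{e\cdot q_i/\tau}$ converge weakly, necessarily to a measure of finite support. The limit points of the continuous function $e\cdot q_i(\tau)/\tau$ form a connected subset of this support. Therefore $q_i(\tau)/\tau$ converges.

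Group the atoms according to this limit. Different groups are eventually out of contact. For the isolated motion of one group in its center of mass frame, the function $F$ with $c=0$ is convex and $o(\tau)$, hence nonincreasing. Since $e$ is arbitrary, the group stays bounded.

(ii) Fix the composition. The set of internal states with $h_0\leq R$ and $|q_i(\tau)|\leq R$ for $\tau\geq0$ has finite measure and is mapped into itself by $\phi_1$. So almost all its points have orbits bounded on $\R$. Discard also the null set of states for which, at some integer time, a coordinate of the momentum of a nonempty proper subgroup vanishes.

Take $c=0$, and let $\pm e$ be a coordinate vector. Then $F$ is convex and bounded, hence constant. A nonempty proper maximizer at $\tau=0$ would give a supporting line of nonzero slope. Thus $F\equiv\kappa^2$, and the choice $I=\{i\}$ yields $|q_i|\leq d\kappa^2$. Finally, a proper subgroup isolated during $[\tau,\infty)$ would have constant nonzero momentum, which contradicts boundedness.
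\end{proof}

Let $m,m_*\in\Omega$ with $u:=v_*-v\neq0$, and let $y\in\R^d$. Consider the isolated motions of two molecules which at time $0$ are at $(0,m)$ and $(y,m_*)$. They are out of contact in the remote past, so exactly one solution of \eqref{newton} agrees with them there. By Lemma \ref{hunziker} this solution ends in fragments. Continue the isolated motion of each fragment back to time $0$, and call $(y_j,m_j')$ its position and state at that time. Then
\begin{equation}\label{cons}
\sum_jh(m_j')=h+h_*,\qquad\text{where } h=h(m),\ h_*=h(m_*).
\end{equation}
Let $Y(m,m_*)$ be the set of those $y$ such that $0\leq y\cdot u\leq|u|^2$ and the two isolated motions are in contact at some time. We write its points as
\begin{equation}\label{ybt}
y=b+\vartheta u,\qquad b\perp u,\quad 0\leq\vartheta\leq1,\qquad dy=|u|\,db\,d\vartheta .
\end{equation}
Here $b$ is the impact parameter, and $-\vartheta$ is the time of closest approach of the centers in the isolated motions.

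\begin{Lemma}\label{scat}
\begin{itemize}
\item[\it(i)] For a.e. $(m,m_*,y)$ all the $m_j'$ belong to $\Omega$. The map $(m,m_*,y)\mapsto(m_j')_j$ is nonsingular, that is, preimages of null sets are null.
\item[\it(ii)] $|Y(m,m_*)|\leq C(h+h_*)^{2d}$.
\item[\it(iii)] If $f,\tilde f\geq0$ are invariant functions on $\Omega$, then
\[
\iint|Y(m,m_*)|\,f(m)\tilde f(m_*)\,dm\,dm_*\leq C\int hf\,dm\int h\tilde f\,dm .
\]
\end{itemize}
\end{Lemma}
\begin{proof}
(i) Add a common translation to the variables. The incoming and outgoing data are then points of the phase space of all the atoms. Fix the partition into fragments and an integer $L$ such that no interaction between molecules or between fragments occurs outside $[-L,L]$. On this set, the map from incoming to outgoing data is the composition of three flows: the incoming isolated flows for time $-L$, the full flow for time $2L$, and the outgoing isolated flows for time $-L$. Each preserves Lebesgue measure, and there are countably many such sets. Nonsingularity follows, and Lemma \ref{hunziker}(ii) gives the first claim.

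(ii) On $Y$ we have $|b|\leq1+d\kappa^2+d\kappa_*^2$. Use \eqref{size} and \eqref{ybt}.

(iii) The number $|Y(\phi_\tau m,\phi_\tau m_*)|$ is the measure of the set of $y$ for which the isolated motions of $(0,m)$ and $(y,m_*)$ have a contact and their closest approach lies in $[\tau-1,\tau]$. Contacts occur within a time $C(m,m_*)$ of the closest approach. A unit ball moving along a curve of length $\ell$ sweeps a volume at most $C(1+\ell)$. By \eqref{size}, the relative speeds of all pairs of atoms add up to at most $2hh_*$. Consequently,
\[
\int_0^L|Y(\phi_\tau m,\phi_\tau m_*)|\,d\tau\leq C'(m,m_*)+CL\,hh_* .
\]
Divide by $L$, integrate against $f\otimes\tilde f$ and let $L\to\infty$. By (ii), Fatou's lemma for the upper limit applies when $f$ and $\tilde f$ are bounded and supported in $\{h\leq E\}$. The general case follows by monotone convergence.
\end{proof}

The collision operator is defined by
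\begin{multline}\label{Q}
\int\psi\,Q(f,\tilde f)\,dm=\frac12\iint\int_{Y(m,m_*)}f(m)\tilde f(m_*)\\
\times\Big[\sum_j\psi(m_j')-\psi(m)-\psi(m_*)\Big]dy\,dm_*\,dm .
\end{multline}
It is symmetric in $f$ and $\tilde f$, and it takes values in functions by Lemma \ref{scat}(i). Moreover, with $p=2d+1$,
\begin{equation}\label{bil}
\|h\,Q(f,\tilde f)\|_{L^1_{x,m}}\leq C\,\|h^pf\|_{L^1_{x,m}}\|h^p\tilde f\|_{L^\infty_xL^1_m}.
\end{equation}

\noindent\textbf{Definition.} A \emph{solution} of \eqref{boltz} on $[0,T)$ is an invariant function $f\geq0$ such that $h^pf$ is bounded in $L^1_{x,m}\cap L^\infty_xL^1_m$, locally in time, and
\[
f(t)=S_tf_0+\int_0^tS_{t-s}\,\Pi Q(f,f)(s)\,ds .
\]

\noindent\textbf{Remark:} Only invariant $f$ and $\psi$ matter for \eqref{boltz}. For these, $\vartheta$ drops out of \eqref{Q} and $dy$ becomes the usual flux $|u|\,db$. The operator contains every channel that the potentials open: elastic and inelastic scattering, exchange of atoms, and dissociation. Recombination through three-body encounters is absent in this limit.

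\section{A traveling Maxwellian barrier for clusters}

Assume (A.1)--(A.3). In this section constants depend only on $d$, $\alpha$ and $\beta$.

Let $Z=(z_1,\dots,z_n)$ be a configuration of molecules. A \emph{coloring} is a partition $P$ of $\{1,\dots,n\}$ into admissible blocks. In the \emph{$P$-motion} each block evolves by \eqref{newton} on its own. Link $a$ and $a'$ as soon as an atom of $z_a$ is in contact with an atom of $z_{a'}$, whatever their colors. The \emph{connection time} $s(Z)\in[0,\infty]$ is the first time at which this graph is connected. Unless a coloring is mentioned, there is a single block.

\begin{Lemma}\label{last}
Fix $P$. For a.e. $Z$ with $0<s(Z)<\infty$ there is a splitting $\{1,\dots,n\}=I\cup J$ such that $s(Z_I),s(Z_J)<s(Z)$, and $s(Z)$ is the first time of contact between the separate motions of $Z_I$ and $Z_J$.
\end{Lemma}
\begin{proof}
The components of the graph on $[0,s(Z))$ move independently up to $s(Z)$. Suppose that there are three or more. Then two of them have their first contact at a time when a third has an atom at distance exactly $\eps$ from one of their atoms. Given the first two, this holds only for a null set of translations of the third.
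\end{proof}

We shall integrate over such contacts by the area formula. Let $c$ be a $C^1$ path, and let $r$ range over a set of points for which $|r+c(s(r))|=\eps$ at some time $s(r)$. Then, for $F\geq0$,
\begin{equation}\label{area}
\int F(r,s(r))\,dr\leq\eps^{d-1}\int\!\!\int_{S^{d-1}}F(\eps\omega-c(s),s)\,|\dot c(s)|\,d\omega\,ds .
\end{equation}

Let $X$ and $V$ be the initial position and velocity of the center of mass of $Z$. Let $\tilde Z$ be the configuration obtained by subtracting them, and define $d\tilde Z$ by $dZ=dX\,dV\,d\tilde Z$. On admissible centered configurations consider the measure
\[
d\nu=\sum_{n\geq1}\frac{\mu^{n-1}}{n!}\,w(\tilde Z)\,d\tilde Z,\qquad w(Z):=\prod_{a}g(\xi_a)M(0,x_a,v_a)^{\kappa(\xi_a)} .
\]
If $\kappa$ is the total mass, then $w(Z)=M(0,X,V)^\kappa w(\tilde Z)$. The center of mass moves freely, so it is weighted by $M(t,\cdot,\cdot)^\kappa$ at every time, independently of the internal history. This gives the basic estimate of the paper. Its decreasing exponent plays the role of the time dependent amplitude in \cite{alonso-gamba}, and is also in the spirit of Ukai's argument \cite{ukai}.

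\begin{Lemma}\label{barrier}
There is $c_0>0$ such that, if $0<T\leq\infty$ and $A\Lambda(T)\leq c_0$, then for all $\eps>0$ and $t<T$,
\[
\int_{\{s(\tilde Z)\leq t\}}h\,e^{\beta h/2}\,d\nu\leq A .
\]
\end{Lemma}
\begin{proof}
Let $\lambda(t)=\beta-2C_1A\Lambda(t)$, with $C_1$ fixed below, and take $c_0\leq\beta/(4C_1)$. Then $\beta/2\leq\lambda\leq\beta$ on $[0,T)$. Define
\[
N^{(n)}_j(t)=\int h^je^{\lambda(t)h}\,d\nu,\qquad j=1,2,
\]
where the integral is over configurations of at most $n$ molecules with $s(\tilde Z)\leq t$. For such a configuration,
\begin{equation}\label{ident}
he^{\lambda(t)h}+\int_{s(\tilde Z)}^t|\lambda'(s)|\,h^2e^{\lambda(s)h}\,ds=he^{\lambda(s(\tilde Z))h}.
\end{equation}
We integrate the right side against $\nu$. Single molecules contribute $A$.

Split the other configurations as in Lemma \ref{last}. Put $r=X_I-X_J$, $W=V_I-V_J$ and $\varrho=\kappa(I)\kappa(J)/\kappa\geq1/2$, and let $h_I,h_J$ be the sizes of $\tilde Z_I,\tilde Z_J$. Then
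\begin{gather*}
d\tilde Z=dr\,dW\,d\tilde Z_I\,d\tilde Z_J,\qquad h=h_I+h_J+\tfrac12\varrho|W|^2,\\
w(\tilde Z)=w(\tilde Z_I)\,w(\tilde Z_J)\,M(0,r,W)^\varrho .
\end{gather*}
A contact of $i\in I$ with $j\in J$ at time $s$ means that $r=c-sW$. Here $c=\eps\omega-\tilde x_i(s)+\tilde x_j(s)$ is computed from the centered motions and does not depend on $W$. Thus $M(0,r,W)=M(s,c,W)$. By \eqref{size}, the relative speeds of all pairs $(i,j)$ add up to at most $h_Ih_J(2+|W|)$. Also, by \eqref{disp} and $\varrho\geq1/2$,
\[
\sup_c\int(2+|W|)(1+\varrho|W|^2)\,e^{\beta\varrho|W|^2/2}M(s,c,W)^\varrho\,dW\leq C\jap s^{-d}.
\]
Now apply \eqref{area} in $r$. There are $\binom{k+l}{k}$ splittings into $k$ and $l$ molecules, and
\[
\frac{\mu^{k+l-1}}{(k+l)!}\binom{k+l}{k}\eps^{d-1}=\frac{\mu^{k-1}}{k!}\,\frac{\mu^{l-1}}{l!}.
\]
Hence the configurations with $2$ to $n$ molecules contribute at most
\[
C_1\int_0^t\jap s^{-d}\iint h_Ih_J(h_I+h_J)\,e^{\lambda(s)(h_I+h_J)}\,d\nu\,d\nu\,ds ,
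\]
where both configurations have at most $n-1$ molecules and are connected by time $s$. This fixes $C_1$. With $N_j^{(0)}=0$, we have obtained from \eqref{ident}
\[
N_1^{(n)}(t)+\int_0^t|\lambda'|N_2^{(n)}\,ds\leq A+2C_1\int_0^t\jap s^{-d}N_1^{(n-1)}N_2^{(n-1)}\,ds .
\]
Suppose that $N_1^{(n-1)}\leq A$ and that $\int_0^t|\lambda'|N_2^{(n-1)}ds$ is finite. Then the right side is at most $A+\int_0^t|\lambda'|N_2^{(n-1)}ds$. Since $N_2^{(n-1)}\leq N_2^{(n)}$, both properties pass to $n$. Let $n\to\infty$.
\end{proof}

We now sum over clusters as in \cite{bgss}. We use the following form of the theorem of Koteck\'y and Preiss \cite{kotecky-preiss}, due to Ueltschi \cite[Theorem 1]{ueltschi}. Given a symmetric measurable relation $\sim$ on a measurable space, let $\Upsilon_1=1$ and
\[
\Upsilon_k(\gamma_1,\dots,\gamma_k)=\sum_{\mathcal G}\prod_{\{i,j\}\in\mathcal G}(-\mathbf 1_{\gamma_i\sim\gamma_j}),
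\]
where $\mathcal G$ runs over the connected graphs on $\{1,\dots,k\}$.

\begin{Theorem}\label{KP}
Let $\pi'$ be a complex measure and $\mathsf a\geq0$ a function such that $\int e^{\mathsf a}d|\pi'|<\infty$ and $\int_{\gamma'\sim\gamma}e^{\mathsf a(\gamma')}d|\pi'|(\gamma')\leq\mathsf a(\gamma)$ for all $\gamma$. Then
\[
\sum_{k\geq0}\frac1{k!}\int\prod_{i<j}\mathbf 1_{\gamma_i\not\sim\gamma_j}\,d\pi'^{\otimes k}=\exp\Big(\sum_{k\geq1}\frac1{k!}\int\Upsilon_k\,d\pi'^{\otimes k}\Big),
\]
and for every $\gamma_1$,
\[
\sum_{k\geq1}\frac1{(k-1)!}\int|\Upsilon_k|\,d|\pi'|(\gamma_2)\cdots d|\pi'|(\gamma_k)\leq e^{\mathsf a(\gamma_1)} .
\]
\end{Theorem}

Fix $t<T$, and take $\eps$ so small that $t_\eps<T$. A \emph{cluster} is an admissible configuration $\gamma$ with $s(\gamma)\leq t_\eps$. Write $\gamma\sim\gamma'$ if the separate motions of the two clusters have a contact during $[0,t_\eps]$. Give clusters the measure $d\pi=\sum_n\frac{\mu^n}{n!}f_0^{\otimes n}dZ$. Since $h(Z)=h(\tilde Z)+\kappa|V|^2/2$ and $\kappa\geq1$,
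\begin{equation}\label{dom}
e^{\beta h(Z)/2}d\pi\leq\mu\,M(0,X,V)^{3/4}\,dX\,dV\;e^{\beta h(\tilde Z)/2}\,d\nu(\tilde Z).
\end{equation}
Fix a cluster $\gamma$ and integrate \eqref{dom} over the clusters $Z\sim\gamma$. For given $\tilde Z$ and $V$, contacts at time zero confine $X$ to a set of measure at most $C\eps^dh(\gamma)h(\tilde Z)$. For later contacts apply \eqref{area} in $X$; the relative speeds add up to at most $h(\gamma)h(\tilde Z)(2+|V|)$. Then \eqref{disp} and Lemma \ref{barrier} give
\[
\int_{Z\sim\gamma}e^{\beta h/2}\,d\pi\leq CA\,(\eps+\Lambda(T))\,h(\gamma).
\]
We decrease $c_0$ so that this is at most $\beta h(\gamma)/4$ for small $\eps$. Theorem \ref{KP} then applies, with $\mathsf a=\beta h/4$, to every $\pi'$ such that $|\pi'|\leq e^{\beta h/4}\pi$.

Every admissible configuration splits in exactly one way into clusters that are pairwise not related by $\sim$. These clusters move independently on $[0,t_\eps]$, and $O_\psi$ is additive over them. If $|\psi|\leq1$, then $|O_\psi|\leq h$. Choosing $\pi'=e^{\zeta O_\psi}\pi$ with $\zeta\in\mathbb C$, $|\zeta|\leq\beta/4$, we find
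\[
\log\mathbb E\,e^{\zeta O_\psi}=\sum_{k\geq1}\frac1{k!}\int\Upsilon_k\,\big(e^{\zeta\sum_iO_\psi(\gamma_i)}-1\big)\,d\pi^{\otimes k}.
\]
The series is analytic in $\zeta$ and bounded by $2\int e^{\beta h/2}d\pi\leq CA\mu$. Cauchy's estimate bounds its second derivative at $0$, which is the variance of $O_\psi$. Its first derivative is $\mathbb E\,O_\psi$. Collecting the terms with $n$ molecules in all, we get $F^\eps=\sum_nF^\eps_n$, where
\begin{equation}\label{Fn}
\int\psi\,dF_n^\eps(t)=\frac{\mu^{n-1}}{n!}\sum_P\int\Upsilon_{|P|}\big((Z_I)_{I\in P}\big)\sum_{I\in P}O_\psi(Z_I)\,f_0^{\otimes n}(Z)\,dZ .
\end{equation}
Here $P$ runs over the partitions of $\{1,\dots,n\}$, and the integral is over those $Z$ for which every $Z_I$ is a cluster.

Finally, let $\psi=\psi(x)\geq0$. The second part of Theorem \ref{KP} gives
\begin{multline*}
\frac1\mu\sum_{k\geq1}\frac1{(k-1)!}\int|\Upsilon_k|\,e^{\beta\sum_ih(\gamma_i)/4}\,O_\psi(\gamma_1)\,d\pi^{\otimes k}\\
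\leq\frac1\mu\int e^{\beta h/2}O_\psi\,d\pi\leq CA\min\big\{\|\psi\|_\infty,\jap t^{-d}\|\psi\|_{L^1}\big\}.
\end{multline*}
In the last step we used \eqref{dom}, \eqref{disp} and Lemma \ref{barrier}. Indeed, a cluster has at most $h(\tilde Z)$ groups, each located at $X+tV$ plus a function of $\tilde Z$. Now $\sum_ih(\gamma_i)$ bounds the number of molecules, the size of each initial molecule, and the size of each observed group. These computations prove the following theorem.

\begin{Theorem}\label{expansion}
Let $A\Lambda(T)\leq c_0$, $t<T$, and let $\eps$ be small enough. Then $\operatorname{Var}O_\psi\leq CA\mu$ whenever $|\psi|\leq1$. Moreover, $F^\eps=\sum_nF^\eps_n$, and for $\psi=\psi(x)\geq0$,
\begin{equation}\label{major}
\sum_{n\geq1}e^{\beta n/8}\int\psi\,e^{\beta h/8}\,d|F_n^\eps(t)|\leq CA\min\big\{\|\psi\|_\infty,\jap t^{-d}\|\psi\|_{L^1}\big\}.
\end{equation}
If $F^{\eps,E}$ corresponds to the datum $f_0\mathbf 1_{\{h\leq E\}}$, then
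\begin{equation}\label{trunc}
\big\|e^{\beta h/8}\big(F^\eps(t)-F^{\eps,E}(t)\big)\big\|\leq CA\,e^{-\beta E/8}.
\end{equation}
\end{Theorem}

\section{Limit of the terms of the expansion}

In this section $n$ and $t$ are fixed and $f_0$ is supported in $\{h\leq E\}$. Constants may depend on $n$, $t$, $E$ and the data, but not on $\eps$ or on the parameter $\delta$ below. All molecules that occur have $h\leq nE$. So their velocities, their diameters in units of $\eps$, and the sets $Y$ are bounded. We have $f_0\leq e^{-\alpha|x|^2}\bar g(m)$, where $\bar g=g\mathbf 1_{\{h\leq E\}}\in L^1(\Omega)$.

\subsection{Collision trees}
A \emph{line} is the isolated motion of one molecule. In a time $\sigma$, its position and state change by
\[
(x,m)\mapsto(x+\sigma v,\phi_{\sigma/\eps}m).
\]
Let $U^\eps_\sigma$ be the corresponding group acting on densities.\\

\noindent\textbf{Definition.} A \emph{tree} with one label is a line, which is both initial and final. A tree with several labels consists of two trees with complementary sets of labels, a final line of each, a sign $\pm$, and a time $s>0$ later than all node times of the two trees. At time $s$ the two chosen lines must be at $(x,m)$ and $(x+\eps y,m_*)$ with $y\in Y(m,m_*)$. These data form a \emph{node}, at which the two \emph{incoming} lines end. If the sign is $+$, the \emph{outgoing} lines start from $(x+\eps y_j,m'_j)$. If it is $-$, they are the continuations of the incoming lines. The final lines are those that have not ended.\\

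A tree $\theta$ with labels $1,\dots,n$ is determined by three kinds of data: finitely many discrete choices (the signs and the atoms carried by each line), the initial data $x_1,m_1,\dots,m_n$, and the pair $(s,y)$ at each of its $n-1$ nodes. We give trees the measure
\[
d\theta=dx_1\prod dm_a\prod ds\,dy,
\]
summed over the discrete choices. We write $Z(\theta)$ for the initial configuration and $\operatorname{sgn}\theta$ for the product of the signs.

At a node, the relative translation $r$ of the two subtrees equals $\eps y-su$ plus a constant. By \eqref{ybt}, $\eps^{d-1}ds\,dy=dr\,d\vartheta$. Hence, for given discrete choices, the map $\theta\mapsto(Z(\theta),(\vartheta))$ is injective and
\begin{equation}\label{jac}
d\theta=\mu^{n-1}\,dZ\prod d\vartheta .
\end{equation}
A change of $\vartheta$ at fixed $Z$ does not alter the lines. It only moves the node time $s=s^\circ+\eps\vartheta$, where $s^\circ$ is the time of closest approach.

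Let $\Theta_n$ be the set of trees with all node times in $(0,t]$, and define
\begin{equation}\label{fneps}
\int\psi\,f_n^\eps(t)=\frac1{n!}\int_{\Theta_n}\operatorname{sgn}\theta\;f_0^{\otimes n}(Z(\theta))\sum_{\text{final lines}}\psi\big(x(t),m(t)\big)\,d\theta .
\end{equation}
Define also $f_1(t)=S_tf_0$ and, for $n\geq2$,
\begin{equation}\label{fn}
f_n(t)=\sum_{k+l=n}\int_0^tS_{t-s}\,\Pi Q(f_k,f_l)(s)\,ds .
\end{equation}

\begin{Lemma}\label{average}
$f_n^\eps(t)\to f_n(t)$ in $L^1(\R^d\times\Omega)$ as $\eps\to0$.
\end{Lemma}
\begin{proof}
Since $f_0$ is invariant, $f_1^\eps=f_1$. For $n\geq2$, cut the trees in \eqref{fneps} at their last node and add the two signs of that node. The final lines that do not issue from it cancel, and we obtain
\[
f_n^\eps(t)=\sum_{k+l=n}\int_0^tU^\eps_{t-s}\,Q^\eps(f^\eps_k,f^\eps_l)(s)\,ds ,
\]
where
\begin{multline*}
\int\psi\,Q^\eps(f,\tilde f)=\frac12\iiint\int_Yf(x,m)\tilde f(x+\eps y,m_*)\\
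\times\Big[\sum_j\psi(x+\eps y_j,m_j')-\psi(x,m)-\psi(x+\eps y,m_*)\Big]dy\,dm_*\,dm\,dx .
\end{multline*}
Let $|f|_\star=\int\sup_x|f|\,dm$. This norm is preserved by $U^\eps$ and is not increased by $\Pi$. For functions supported in $\{h\leq nE\}$ and $\eps\geq0$, Lemma \ref{scat} gives
\[
|Q^\eps(f,\tilde f)|_\star\leq C|f|_\star|\tilde f|_\star,\qquad\|Q^\eps(f,\tilde f)\|_{L^1}\leq C\|f\|_{L^1}|\tilde f|_\star .
\]
Thus the $f_k^\eps$ and $f_k$ are bounded in both norms on $[0,t]$.

For fixed $f$ and $\tilde f$ we have $Q^\eps(f,\tilde f)\to Q(f,\tilde f)$ in $L^1$. This follows from the continuity of translations in $L^1_x$ and dominated convergence in $(m,m_*,y)$. By induction on $n$ and the symmetry of $Q^\eps$, we deduce that $Q^\eps(f_k^\eps,f_l^\eps)\to Q(f_k,f_l)$ in $L^1((0,t)\times\R^d\times\Omega)$.

It remains to see that, for any $H$ in this space,
\[
\int_0^tU^\eps_{t-s}H(s)\,ds\to\int_0^tS_{t-s}\Pi H(s)\,ds\quad\text{in }L^1 .
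\]
By density we may assume that $s\mapsto S_{t-s}H(s)$ is a step function. The claim is then the mean ergodic theorem.
\end{proof}

\subsection{Regular trees}
We must show that the actual motions are described by trees. For translation invariant sets of trees or of configurations, set
\[
|\mathcal A|=\int_{\mathcal A}\prod_a\bar g(m_a)\,\frac{d\theta}{dx_1},\qquad\text{respectively}\qquad|\mathcal A|=\mu^{n-1}\int_{\mathcal A}\prod_a\bar g(m_a)\,\frac{dZ}{dx_1}.
\]
The \emph{lifetime} of a line is the closed interval between the times $s^\circ$ of its nodes. It starts at $0$ for an initial line and ends at $t_\eps$ for a final one. A tree in $\Theta_n$ is \emph{$\delta$-regular} if:
\begin{itemize}
\item[\it(R.1)] The times $s^\circ$ lie in $[\delta,t-\delta]$ and are at least $\delta$ apart.
\item[\it(R.2)] At each node, the two incoming lines have relative speed at least $\delta$, and so do any two outgoing lines. The incoming lines have no contact with each other before $s^\circ-\eps/\delta$, and the outgoing lines have none after $s^\circ+\eps/\delta$. If the sign is $+$, the scattering solution coincides with the outgoing lines after $s^\circ+\eps/\delta$.
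\item[\it(R.3)] The contacts inside each final line during $[t,t+\eps/\delta]$ connect its atoms.
\item[\it(R.4)] If two lines have no common node, their centers are at distance at least $\delta$ during their common lifetime.
\end{itemize}
These conditions do not involve the variables $\vartheta$. Let $\mathcal B_\delta\subset\Theta_n$ be the set of trees that are not $\delta$-regular.

\begin{Lemma}\label{regular}
$\displaystyle\lim_{\delta\to0}\limsup_{\eps\to0}|\mathcal B_\delta|=0$.
\end{Lemma}
\begin{proof}
Fix the discrete choices and the node times. The remaining variables carry the measure $\prod\bar g(m_a)dm_a\prod dy$. Its mass is bounded, as we see by integrating the variables $y$ from the last node backwards. In the same way, when a quantity depends only on some lines and their ancestors, the other variables can be integrated out at the cost of a factor $C$. All estimates below are uniform in $\eps$ and in the node times. Condition (R.1) fails only for a set of node times of measure $O(\delta+\eps)$.

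\emph{Step 1: conditions (R.2) and (R.3).} We claim that the following distributions are uniformly integrable: that of the state of any line at any given time, that of $(m,m_*,y)$ at any node, and the joint distribution of the outgoing states at any node.

All of them live on spaces of finite measure. There, uniform integrability is preserved by products, by measure preserving maps such as $\phi_\tau$, and by any fixed nonsingular map. The initial states have density $\bar g$. The two incoming lines of a node have disjoint ancestors, so the distribution of $(m,m_*,y)$ is bounded by a product of two uniformly integrable measures and $C\,dy$. The outgoing states are nonsingular functions of $(m,m_*,y)$ by Lemma \ref{scat}(i). The claim follows by induction in chronological order.

Condition (R.2) depends only on $(m,m_*,y)$, and (R.3) only on the state of a final line at time $t$. By Lemma \ref{hunziker} and the definition of a molecule, they fail on sets whose Lebesgue measure tends to zero with $\delta$. So, given $\eta>0$, there is $\delta_1$ such that for small $\eps$ conditions (R.1)--(R.3) hold with $\delta_1$ outside a set of trees of measure at most $\eta$. We work outside this set.

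\emph{Step 2: condition (R.4).} Let $e_1,e_2$ be lines with no common node, and let $\sigma$ belong to both lifetimes. Follow the path from $e_1$ to $e_2$ in the tree. Call a node on this path \emph{extremal} if the two lines of the path at that node are both incoming or both outgoing.

There is an extremal node, for otherwise one line would descend from the other and their lifetimes would be disjoint. If there is exactly one, then $e_1,e_2$ are both its descendants or both its ancestors, and one of them is not attached to it. In that case $\sigma$ is at least $\delta_1$ away from its time $s^\circ$. If there are several, $\sigma$ is at least $\delta_1/2$ away from one of their times. In all cases some extremal node $c$ has $|\sigma-s_c|\geq\delta_1/3$ for small $\eps$.

Let $e,e'$ be the lines of the path at $c$. Removing $c$ leaves disjoint \emph{branches} containing $e$ and $e'$, and we may suppose that they contain $e_1$ and $e_2$, respectively. By (R.2), the centers of all lines at a node are within $C\eps/\delta_1$ of each other. Summing the displacements along the path, we find
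\[
x_{e_1}(\sigma)-x_{e_2}(\sigma)=(\sigma-s_c)(v_e-v_{e'})+R(\sigma)+O(\eps/\delta_1).
\]
The function $R$ is affine in $\sigma$ with bounded coefficients. It depends only on the node times and on differences of velocities within each branch. If $|x_{e_1}(\sigma)-x_{e_2}(\sigma)|<\delta$ and $\eps$ is small, then $v_e-v_{e'}$ lies within $6\delta/\delta_1$ of the curve
\[
\sigma\mapsto-\frac{R(\sigma)}{\sigma-s_c},\qquad|\sigma-s_c|\geq\delta_1/3 .
\]
For given $R$, this neighborhood has Lebesgue measure at most $C(\delta_1)\,\delta^{d-1}$.

Suppose first that $e,e'$ are incoming at $c$. The two branches then depend on disjoint sets of variables. Suppose next that they are outgoing. By Step 1, the joint distribution of their states at $c$ is at most $K(\eta)\,dm\,dm'$ on $\{h,h'\leq nE\}$, plus a measure of mass at most $\eta$. The latter contributes at most $C\eta$. Under the former, the two branches again depend on disjoint sets of variables, with $e$ and $e'$ in the role of initial lines.

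In both cases, the measure of each branch is bounded by the restriction to bounded velocities of a measure that is invariant under adding a common vector to all velocities of the branch. This operation on the first branch translates $v_e-v_{e'}$ and leaves $R$ unchanged. Integrating over it first, we bound the measure of the trees in question by $C(\delta_1,\eta)\,\delta^{d-1}+C\eta$. Sum over the finitely many choices of $e_1,e_2,c$. Then let $\delta\to0$, and finally $\eta\to0$.
\end{proof}

A coloring $P$ is \emph{compatible} with a tree if the sign of each node is $+$ exactly when its incoming lines have the same color. Let $\theta$ be $\delta$-regular, let $P$ be compatible with it, and let $\eps$ be small in terms of $\delta$. Then the $P$-motion of $Z(\theta)$ follows the tree on $[0,t_\eps]$.

Indeed, we argue in chronological order. Outside the windows $|\sigma-s^\circ|\leq\eps/\delta$, different lines are out of contact by (R.2) and (R.4). During a window, the atoms of the node stay within $C\eps/\delta$ of one point. Every other line is at distance at least $\delta^2/2$ from this point, by (R.4), or by (R.1) and (R.2) if it shares a node with an incoming line. So the encounter takes place in isolation, and it contains a contact because $y\in Y$. By (R.3), the groups observed at time $t$ are the final lines. In particular, $Z(\theta)$ and $P$ determine $\theta$ up to the variables $\vartheta$.

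Fix $P$. Let $\mathcal K$ be the set of configurations with $s(Z)\leq t_\eps$ in the $P$-motion. Let $\mathcal K_\delta\subset\mathcal K$ be the set of those equal to $Z(\theta)$ for a $\delta$-regular tree compatible with $P$.

\begin{Lemma}\label{cover}
$|\mathcal K|\leq C$ and $\displaystyle\lim_{\delta\to0}\limsup_{\eps\to0}|\mathcal K\setminus\mathcal K_\delta|=0$.
\end{Lemma}
\begin{proof}
We use induction on $n$, for all colorings. The case $n=1$ is contained in Lemma \ref{regular}. For $n\geq2$, the configurations with $s(Z)=0$ have measure at most $C(\mu\eps^d)^{n-1}=C\eps^{n-1}$.

Split the others as in Lemma \ref{last}, and apply \eqref{area} to the relative translation of the two parts. Velocities are bounded. Hence the configurations with $Z_I\in\mathcal A_I$, $Z_J\in\mathcal A_J$ and $s(Z)\in\mathcal T$ have measure at most
\[
C\,|\mathcal A_I|\,|\mathcal A_J|\,|\mathcal T| ,
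\]
where $\mathcal T$ may depend on the two parts and $|\mathcal T|$ then denotes a bound for its length. This proves $|\mathcal K|\leq C$.

By the same bound and the induction hypothesis, we may assume that $Z_I$ and $Z_J$ come from $\delta$-regular trees. At the cost of $C(\delta+\sqrt\eps)$, we may assume that $s(Z)\in[\delta,t-\delta]$ and that $s(Z)$ is at least $\delta$ away from their node times. We may also assume that every final line of one tree has relative speed at least $\delta$ with respect to every final line of the other. The excluded pairs have measure tending to zero with $\delta$, by Step 1 of the previous proof.

Both parts are connected before $s(Z)$, so all their nodes precede $s(Z)$. The contact at time $s(Z)$ is therefore between two final lines, whose closest approach is within $C\eps/\delta$ of $s(Z)$. Thus, for almost every such $Z$ and every choice of the variables $\vartheta$, we have $Z=Z(\theta)$ for a tree $\theta\in\Theta_n$ compatible with $P$. By \eqref{jac}, those $Z$ for which $\theta$ is not $\delta$-regular have measure at most $|\mathcal B_\delta|$. Lemma \ref{regular} concludes the proof.
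\end{proof}

\begin{Theorem}\label{termwise}
If $f_0$ is supported in $\{h\leq E\}$, then $\|F_n^\eps(t)-f_n(t)\|\to0$ for every $n$.
\end{Theorem}
\begin{proof}
Let $|\psi|\leq1$. For each $P$, the integrand in \eqref{Fn} vanishes outside $\mathcal K$ and is bounded by $Ce^{-\alpha|x_1|^2}\prod\bar g(m_a)$. We restrict the integral to $\mathcal K_\delta$, and the integral in \eqref{fneps} to $\delta$-regular trees.

For a regular tree there is exactly one compatible coloring whose blocks are clusters. It is obtained by merging the colors of the incoming lines at each $+$ node. For this coloring, the graph of the relation $\sim$ on the blocks is a tree whose edges are the $-$ nodes. Hence $\Upsilon_{|P|}=\operatorname{sgn}\theta$. Also, $\sum_IO_\psi(Z_I)$ is the sum of $\psi$ over the final lines.

By \eqref{jac} and $\int d\vartheta=1$, the two restricted integrals are equal. Therefore
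\[
\|F_n^\eps(t)-f_n^\eps(t)\|\leq C\Big(|\mathcal B_\delta|+\sum_P|\mathcal K\setminus\mathcal K_\delta|\Big),
\]
and Lemmas \ref{average}, \ref{regular} and \ref{cover} give the result.
\end{proof}

\section{The Boltzmann--Grad limit for reacting gases}

We can now prove the main result. Since $\Lambda(T)\leq T$ and $\Lambda(\infty)<\infty$, it covers $T=c_0/A$ for arbitrary data, and $T=\infty$ when $A\leq c_0/\Lambda(\infty)$.

\begin{Theorem}\label{main}
Let $d\geq2$ and assume (A.1)--(A.3). There are constants $c_0,C>0$, depending only on $d$, $\alpha$ and $\beta$, such that the following holds whenever $0<T\leq\infty$ and $A\Lambda(T)\leq c_0$.
\begin{itemize}
\item[\it(i)] Equation \eqref{boltz} has a unique solution $f$ on $[0,T)$, and
\begin{equation}\label{decay}
\iint e^{\beta h/8}f(t)\,dm\,dx\leq CA,\qquad\Big\|\int e^{\beta h/8}f(t)\,dm\Big\|_{L^\infty_x}\leq\frac{CA}{\jap t^{d}}.
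\end{equation}
\item[\it(ii)] For every $t\in[0,T)$, as $\eps\to0$,
\[
\|F^\eps(t)-f(t)\|\to0\qquad\text{and}\qquad\sup_{|\psi|\leq1}\mathbb E\,\Big|\frac{O_\psi}{\mu}-\iint\psi f(t)\,dm\,dx\Big|^2\to0 .
\]
\end{itemize}
\end{Theorem}
\begin{proof}
Suppose first that $f_0$ is supported in $\{h\leq E\}$. By Theorem \ref{termwise} and Fatou's lemma, the functions $f_n$ satisfy \eqref{major}. Hence $\sum_n|f_n|$ satisfies \eqref{decay}, and $F^\eps(t)$ converges in total variation to $f(t):=\sum_nf_n(t)$. The function $f$ is invariant because each $f_n$ is, and nonnegative because $F^\eps$ is. By \eqref{bil} we may sum \eqref{fn} over $n$, so $f$ is a solution.

For general data, let $f^E$ be the solution just obtained for the datum $f_0\mathbf 1_{\{h\leq E\}}$. By \eqref{trunc} and Fatou's lemma, $e^{\beta h/8}f^E$ is a Cauchy family in $L^1$ as $E\to\infty$, uniformly in time. Its limit $e^{\beta h/8}f$ defines a function $f$ that satisfies \eqref{decay}, and $f$ is a solution by \eqref{bil}. A second use of \eqref{trunc} shows that $F^\eps(t)\to f(t)$.

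The law of large numbers follows from the variance bound in Theorem \ref{expansion}. Uniqueness is a consequence of Theorem \ref{stab} below.
\end{proof}

\subsection{$L^1$ stability and large time behavior}
The following estimate is the analog for \eqref{boltz} of the $L^1$-stability in \cite{alonso-gamba}. Its proof uses the classical weighted argument for hard spheres, see \cite{diblasio}, with the size $h$ as the weight.

\begin{Theorem}\label{stab}
Any two solutions $f,\tilde f$ of \eqref{boltz} on $[0,T)$ satisfy
\[
\|h(f-\tilde f)(t)\|_{L^1}\leq\|h(f_0-\tilde f_0)\|_{L^1}\exp\Big(C\int_0^t\|h^2(f+\tilde f)(s)\|_{L^\infty_xL^1_m}\,ds\Big).
\]
For the solutions of Theorem \ref{main}, the exponential is bounded independently of time. If $T=\infty$, then for these solutions $S_{-t}f(t)$ converges in $L^1(h\,dm\,dx)$ as $t\to\infty$.
\end{Theorem}
\begin{proof}
The difference $D=f-\tilde f$ solves $\partial_tD+v\cdot\nabla_xD=\Pi Q(D,f+\tilde f)$. We test this equation with $\chi=h\operatorname{sgn}D$. This function is invariant, so $\Pi$ can be dropped. By \eqref{cons},
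\[
D(m)\Big[\sum_j\chi(m_j')-\chi(m)-\chi(m_*)\Big]\leq2\,|D(m)|\,h_* .
\]
Lemma \ref{scat}(iii), applied to $|D|$ and $h(f+\tilde f)$, then gives
\[
\frac d{dt}\|hD\|_{L^1}\leq C\,\|h^2(f+\tilde f)\|_{L^\infty_xL^1_m}\,\|hD\|_{L^1}.
\]
Gronwall's lemma yields the estimate. Under \eqref{decay}, the coefficient is $O(\jap t^{-d})$. By \eqref{bil}, so is $\|h\,\Pi Q(f,f)(t)\|_{L^1}$. Both are integrable in time, which proves the last two claims.
\end{proof}

\noindent\textbf{Remark:} In particular, the chemical composition of a rare cloud expanding in vacuum freezes. The number of molecules of each composition in $f(t)$ is within $O(t^{1-d})$ of a limit.

\end{document}
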